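\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Ex}{\mathrm{Ex}}
\newcommand{\gs}{\mathrm{gs}}
\newcommand{\hf}{\mathrm{hf}}
\newcommand{\TF}{\mathrm{TF}}
\newcommand{\G}{\mathrm{G}}
\newcommand{\bg}{\bar\gamma}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\tr}[1]{\mathrm{tr}_1\{#1\}}
\newcommand{\trr}[1]{\mathrm{tr}_2\{#1\}}
\DeclareMathOperator{\re}{Re}

\title{Sharp Fermion Correlation Inequalities\\
and the Accuracy of the Hartree--Fock Approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the optimal constant in Bach's fermion correlation estimate is $2$, and that the
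optimal estimate follows from the G- and P-Conditions. Adding the Q-Condition, we obtain a second
sharp inequality, in which the local particle number is replaced by a commutator norm. An
energy-resolved correlation inequality then shows that the Hartree--Fock energy of a neutral atom
of charge $Z$ exceeds the ground state energy by at most $CZ(\log Z)^3$. The previous bound was
$C_\varepsilon Z^{11/7+\varepsilon}$.

\medskip\noindent
Mathematics Subject Classification: 81V70, 81V45.\\
Keywords and Phrases: correlation estimate, representability conditions, correlation energy.
\end{abstract}

\section{Introduction}

A neutral atom with nuclear charge $Z\in\mathbb N$ is described by the Hamiltonian
\[
H(Z):=\sum_{n=1}^{Z}\Big(-\Delta_{x_n}-\frac{Z}{|x_n|}\Big)+\sum_{1\le n<m\le Z}\frac1{|x_n-x_m|}
\]
on $\bigwedge^Z L^2(\mathbb R^3;\mathbb C^2)$. We write $E_\gs(Z)$ for the bottom of its spectrum
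and $E_\hf(Z)$ for the Hartree--Fock (HF) energy, the infimum of its expectation in Slater
determinants. Bach \cite{Bach} proved that, for every $\varepsilon>0$,
\begin{equation}\label{old}
0\le E_\hf(Z)-E_\gs(Z)\le C_\varepsilon Z^{\frac53-\frac2{21}+\varepsilon}
=C_\varepsilon Z^{\frac{11}7+\varepsilon}.
\end{equation}
We are not aware of a later improvement of this exponent. Non-rigorous semiclassical computations
and numerical data indicate that the true order is $Z\log Z$ \cite{KR,BCGP}.

The many-body input for \eqref{old} is an inequality between the one- and two-particle density
matrices $\gamma$ and $\Gamma$ of a fermion state. Let
$\Gamma^{(\mathrm T)}:=\Gamma-(1-\Ex)(\gamma\otimes\gamma)$, where $\Ex$ exchanges the two tensor
factors. For a one-particle operator $0\le X\le1$ set
\[
T(X):=\trr{(X\otimes X)\Gamma^{(\mathrm T)}},\qquad b:=\tr{X\gamma},\qquad
a:=\sqrt{\tr{X(\gamma-\gamma^2)}} .
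\]
The fermion correlation estimate says that, for orthogonal projections $X$,
\begin{equation}\label{corr}
T(X)\ge-b\,\min\{1;\ \mathrm{const}\cdot a\}.
\end{equation}
Bach's constant is $7.554$ (see the statement in \cite{Chr}). Graf and Solovej \cite{GS} gave
another derivation. Bach, Kn\"orr and Menge \cite[Theorems 1.1 and 5.1]{BKM} showed that
\eqref{corr}, with the constant $10$, holds for every admissible pair $(\gamma,\Gamma)$ obeying
the G- and P-Conditions of representability theory. These notions are recalled in Section 2.
Christiansen \cite{Chr} complemented \eqref{corr} by a global Hilbert--Schmidt bound on
$\Gamma^{(\mathrm T)}$.

Our first result is the optimal form of the theorem of \cite{BKM}.

\begin{thm}\label{A}
Let $(\gamma,\Gamma)$ be admissible and fulfill the G- and P-Conditions. Then, for all
$0\le X\le1$,
\[
T(X)\ge-b\,\min\{1;\ 2a\}.
\]
The constant $2$ cannot be lowered, even if $X$ is a projection and $(\gamma,\Gamma)$ comes from
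a wave function.
\end{thm}

If $X$ localizes to a ball in a Fermi gas, then $b$ is proportional to the volume. The quantity
$w:=\frac12\|[\gamma,X]\|_2^2\le b$, where $\|\cdot\|_2$ is the Hilbert--Schmidt norm, only sees
pairs of points on opposite sides of the boundary and can be much smaller.

\begin{thm}\label{B}
Let $(\gamma,\Gamma)$ be admissible and fulfill the G-, P- and Q-Conditions. Then, for all
orthogonal projections $X$,
\[
T(X)\ge-a^2-2a\big(\sqrt{1+a^2}-a\big)\,w .
\]
For every $a_0>0$ there is a sequence of wave functions and projections along which $a\to a_0$,
$w\to\infty$, and the ratio of the two sides tends to $1$.
\end{thm}

Equivalently, the variance of the number of particles in the range of $X$ is at least
$(\sqrt{1+a^2}-a)^2w$. For large $a$, \eqref{corr} says no more than that this variance is
nonnegative.

The third result improves \eqref{old} to the predicted order, up to the power of the logarithm.
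Let
\[
\cE(\gamma,\Gamma):=\tr{(-\Delta-Z|x|^{-1})\gamma}+\tfrac12\trr{|x-y|^{-1}\Gamma}.
\]

\begin{thm}\label{C}
There is a universal constant $C$ with the following property. Let $Z\ge2$, and let
$(\gamma,\Gamma)$ be admissible with $\tr\gamma=Z$ and finite kinetic energy, and fulfill the
G-, P- and Q-Conditions. Then $\cE(\gamma,\Gamma)\ge E_\hf(Z)-CZ(\log Z)^3$. In particular,
\[
0\le E_\hf(Z)-E_\gs(Z)\le CZ(\log Z)^3 .
\]
\end{thm}

As in \cite{BKM}, we regard the G-Condition as the positivity of a Hermitian form. Theorems
\ref{A} and \ref{B} come from Robertson's uncertainty relation for this form, with $[\gamma,X]$
as the variable conjugate to $X$. For Theorem \ref{C} we complete a square, as in
\cite{Bach,GS,BKM}, but decompose $X$ along the spectrum of the HF operator. The idea of
controlling particle--hole operators by the energy of the excitations, rather than their number,
is due to Hainzl, Porta and Rexze \cite{HPR}. It underlies the computation of the correlation
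energy of mean-field gases on a torus \cite{BNPSS,CHN}; see \cite{BLPS} for a recent upper bound
in the thermodynamic limit. For atoms we need a version that is local in space, together with
Solovej's bound on the HF potential \cite{Sol}.

\section{Density Matrices and the G-, P- and Q-Conditions}

Let $\fh$ be a separable Hilbert space, and let $\mathrm{tr}_1$ and $\mathrm{tr}_2$ be the traces
on $\fh$ and $\fh\otimes\fh$. A pair $(\gamma,\Gamma)$ of trace class operators on these spaces is
\emph{admissible} if $0\le\gamma\le1$, $\tr\gamma\in\mathbb N$, and
$\Ex\,\Gamma=\Gamma\,\Ex=-\Gamma$. We write $\bg:=1-\gamma$ and define, for bounded $A$ and $B$,
\begin{align*}
\langle A,B\rangle_\G&:=\trr{(A^*\otimes B)\Gamma}+\tr{\gamma A^*B}
-\overline{\tr{A\gamma}}\,\tr{B\gamma},\\
\langle A,B\rangle_0&:=\tr{\gamma A^*\bg B}.
\end{align*}
The three conditions are
\[
\text{(G)}\ \ \langle A,A\rangle_\G\ge0\ \text{for all }A,\qquad
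\text{(P)}\ \ \Gamma\ge0,\qquad
\text{(Q)}\ \ \Gamma\ge(1-\Ex)(\gamma\otimes\gamma-\bg\otimes\bg).
\]
The density matrices of an $N$-fermion state, normalized to have traces $N$ and $N(N-1)$, are
admissible and fulfill all three \cite[Corollary 3.3]{BKM}. In this case
$\langle A,B\rangle_\G$ is the covariance of the second quantizations of $A$ and $B$.

From now on $(\gamma,\Gamma)$ is admissible and fulfills (G) and (P). The two forms define
seminorms $\|A\|_\G$ and $\|A\|_0=\|\bg^{1/2}A\gamma^{1/2}\|_2$, which are continuous in the
operator norm. The bilinear form $T(A,B):=\trr{(A\otimes B)\Gamma^{(\mathrm T)}}$ is symmetric,
and the definitions give
\begin{align}
T(A^*,B)&=\langle A,B\rangle_\G-\langle A,B\rangle_0,\label{TG}\\
\langle A,B\rangle_\G-\langle B^*,A^*\rangle_\G&=\tr{\gamma[A^*,B]}.\label{comm}
\end{align}
For $0\le X\le1$ we have $\|X\|_0^2=w+\tr{X^2\gamma\bg}$. Moreover, (G) and (P) give
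$\trr{(X\otimes X)\Gamma}\ge\max\{b^2-b;0\}$, so that
\begin{equation}\label{triv}
T(X)\ge\tr{X\gamma X\gamma}-\min\{b;b^2\}\ge-\min\{b;b^2\}.
\end{equation}

\begin{lem}\label{fac}
Let $B_1$ and $B_2$ be bounded operators.
\begin{itemize}
\item[i)] If $B_1$ is Hilbert--Schmidt, then $\|B_1B_2\|_\G$ and $\|B_1B_2\|_0$ are at most
$\|B_1\|_2\|B_2\gamma^{1/2}\|_2$.
\item[ii)] If both are Hilbert--Schmidt and (Q) holds, then these seminorms are also at most
$\|\bg^{1/2}B_1\|_2\|B_2\|_2$.
\item[iii)] If $M\ge0$ is trace class, then $\trr{(M\otimes M)\Gamma}\le(\tr M)^2-\tr{M^2}$.
\end{itemize}
\end{lem}

\begin{proof}
The bounds on $\|\cdot\|_0$ are immediate. With
$\pi(y,z):=\langle y\otimes z|\Gamma(y\otimes z)\rangle$, antisymmetry gives
\begin{equation}\label{rank1}
\big\||y\rangle\langle z|\big\|_\G^2=\|y\|^2\langle z|\gamma z\rangle
-|\langle y|\gamma z\rangle|^2-\pi(y,z).
\end{equation}
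By (P) this is at most $\|y\|^2\|\gamma^{1/2}z\|^2$. By (Q),
\[
\pi(y,z)\ge\langle y|\gamma y\rangle\langle z|\gamma z\rangle-|\langle y|\gamma z\rangle|^2
-\langle y|\bg y\rangle\langle z|\bg z\rangle,
\]
so \eqref{rank1} is also at most $\|\bg^{1/2}y\|^2\|z\|^2$. For an orthonormal basis $(e_j)$, the
series $B_1B_2=\sum_j|B_1e_j\rangle\langle B_2^*e_j|$ converges in norm. The triangle and
Cauchy--Schwarz inequalities yield i) and ii). Finally, $\pi(y,y)=0$, and $\pi(y,z)\le1$ for unit
vectors because \eqref{rank1} is nonnegative. Expanding $M$ in its eigenvectors proves iii).
\end{proof}

\section{Correlation Inequalities from G- and P-Conditions}

Fix $0\le X\le1$, and set $\beta:=\tr{X\gamma^2}=b-a^2$ and $u:=\sqrt{1+a^2}$. Theorem \ref{A}
combines the following two estimates.

\begin{thm}\label{two}
The G- and P-Conditions imply
\begin{align}
T(X)&\ge-a^2-2a\beta(u-a),\label{I}\\
T(X)&\ge(\beta-au)_+^2-b^2.\label{II}
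\end{align}
\end{thm}

These are proved in Sections 3.2 and 3.3. We first draw the conclusion.

\begin{proof}[Proof of the inequality in Theorem \ref{A}]
By \eqref{triv} it suffices to show $T(X)\ge-2ab$ for $a\le\frac12$. If $\beta\le au$, then
$b\le a(u+a)\le2a$, and $T(X)\ge-b^2\ge-2ab$. Otherwise \eqref{II} reads
$T(X)\ge a^2-2a\beta(u+a)$. Let $t:=a/(1+u)$, so that $0\le t\le a$ and $u-ta=1$. Adding
\eqref{I} and \eqref{II} with the weights $\frac{1+t}2$ and $\frac{1-t}2$ gives
\[
T(X)\ge-ta^2-2a\beta\ge-a^3-2a\beta\ge-2ab.\qedhere
\]
\end{proof}

\subsection{Preparation}

Let $\Xi:=[\gamma,X]$. For self-adjoint $H$ put $\kappa_H:=\frac12\tr{\gamma[\Xi,H]}$.

\begin{lem}\label{unc}
Let $A-A^*=\Xi$ and $\|A\|_\G\le s$. If $\kappa_H\ge\max\{0;\tr{\gamma[A,A^*]}\}$, then
\[
\|\Xi\|_\G\le\sqrt{s^2+\kappa_H}+s,\qquad\|H\|_\G\ge\sqrt{s^2+\kappa_H}-s.
\]
\end{lem}

\begin{proof}
By \eqref{comm}, $\|A^*\|_\G^2=\|A\|_\G^2+\tr{\gamma[A,A^*]}\le s^2+\kappa_H$. The triangle
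inequality gives the first bound. Since $\Xi^*=-\Xi$, \eqref{comm} also shows
$\re\langle H,\Xi\rangle_\G=-\kappa_H$. Hence $\|H\|_\G\|\Xi\|_\G\ge\kappa_H$, which gives the
second.
\end{proof}

We apply this with $A_0:=\gamma X\bg$, for which $A_0-A_0^*=\Xi$. Lemma \ref{fac} i), with
$B_1=\gamma X^{1/2}$ and $B_2=X^{1/2}\bg$, yields
\[
\|A_0\|_\G\le s:=a\sqrt\beta .
\]
Let $Y:=\gamma X$ and $\kappa:=\kappa_{Y+Y^*}$. In an eigenbasis of $\gamma$ with eigenvalues
$\lambda_i$, put $m_{ij}:=\frac12|X_{ij}|^2(\lambda_i-\lambda_j)^2$. Symmetrizing in $i$ and $j$,
we find
\begin{gather*}
\kappa_X=w=\sum_{i,j}m_{ij},\qquad\kappa=\sum_{i,j}m_{ij}(\lambda_i+\lambda_j),\\
\tr{\gamma[A_0,A_0^*]}=\sum_{i,j}m_{ij}(\lambda_i+\lambda_j-2\lambda_i\lambda_j).
\end{gather*}
We have $\lambda_i+\lambda_j-2\lambda_i\lambda_j\le1$, and both $(\lambda_i-\lambda_j)^2$ and
$(\lambda_i-\lambda_j)^2(\lambda_i+\lambda_j)$ are at most $\lambda_i^2+\lambda_j^2$. Therefore
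\begin{equation}\label{kap}
\tr{\gamma[A_0,A_0^*]}\le\min\{w;\kappa\},\qquad\max\{w;\kappa\}\le\tr{X^2\gamma^2}\le\beta .
\end{equation}

\subsection{Estimation of the Variance}

Lemma \ref{unc} with $H=X$ gives $\|X\|_\G^2\ge w-2s(\sqrt{s^2+w}-s)$. Since
$\|X\|_0^2\le w+a^2$ and $w\le\beta$, \eqref{TG} yields
\[
T(X)\ge-a^2-2s\big(\sqrt{s^2+\beta}-s\big),
\]
which is \eqref{I}.

\subsection{Estimation of the Pair Density}

Lemma \ref{unc} with $H=Y+Y^*$, together with $Y-Y^*=\Xi$ and \eqref{kap}, gives
\begin{equation}\label{YY}
\re\langle Y^*,Y\rangle_\G=\tfrac14\big(\|Y+Y^*\|_\G^2-\|\Xi\|_\G^2\big)
\ge-s\sqrt{s^2+\kappa}\ge-a\beta u .
\end{equation}
For $t\ge0$ we test (P) with the positive operator
$(1-t\gamma\otimes\gamma)(X\otimes X)(1-t\gamma\otimes\gamma)$. With $M:=\gamma X\gamma$ this
gives
\[
\trr{(X\otimes X)\Gamma}\ge2t\re\trr{(Y\otimes Y)\Gamma}-t^2\,\trr{(M\otimes M)\Gamma}.
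\]
Here $\trr{(Y\otimes Y)\Gamma}=\langle Y^*,Y\rangle_\G+\beta^2-\tr{X\gamma X\gamma^2}$, and
Lemma \ref{fac} iii) bounds the last trace by $\beta^2-\tr{X\gamma^2X\gamma^2}$. Using
\eqref{YY}, we obtain
\[
T(X)\ge2t\beta(\beta-au)-t^2\beta^2-b^2+\big\|X^{1/2}(\gamma-t\gamma^2)X^{1/2}\big\|_2^2 .
\]
Dropping the last term and choosing $t\beta=(\beta-au)_+$ proves \eqref{II}.

\section{The Q-Condition and Optimality}

\subsection{Estimation by the Commutator}

Assume (Q), and let $X$ be a projection. Then $\|X\|_0^2=w+a^2$. By \eqref{TG} and Lemma
\ref{unc} with $H=X$, the inequality in Theorem \ref{B} is a consequence of the next lemma.

\begin{lem}
There is an operator $A$ with $A-A^*=\Xi$, $\tr{\gamma[A,A^*]}\le w$ and $\|A\|_\G\le a\sqrt w$.
\end{lem}

\begin{proof}
Choose an orthonormal basis $(x_j)$ of the range of $X$ with $X\gamma x_j=\mu_jx_j$. Put
\[
\sigma_j:=\|(1-X)\gamma x_j\|,\qquad
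\alpha_j:=\langle x_j|\gamma\bg x_j\rangle=\mu_j(1-\mu_j)-\sigma_j^2 .
\]
Then $\sum_j\sigma_j^2=w$ and $\sum_j\alpha_j=a^2$. Let $R:=\sum_j\alpha_j|x_j\rangle\langle x_j|$
and
\[
A:=A_0-R=\sum_jA_j,\qquad
A_j:=|\gamma x_j\rangle\langle\bg x_j|-\alpha_j|x_j\rangle\langle x_j|\quad(j\ge1).
\]
Clearly $A-A^*=\Xi$ and $[A,A^*]=[A_0,A_0^*]+[R,\Xi]$. Since
\[
\tr{\gamma[R,\Xi]}=\tr{R(2\gamma X\gamma-X\gamma^2-\gamma^2X)}=-2\sum_j\alpha_j\sigma_j^2\le0,
\]
the second assertion follows from \eqref{kap}.

For the third it suffices, by the triangle and Cauchy--Schwarz inequalities, to prove
$\|A_j\|_\G^2\le\sigma_j^2\alpha_j$. We drop the index from $x_j,\mu_j,\sigma_j,\alpha_j$. If
$\sigma=0$, then $A_j=0$. Otherwise $\gamma x=\mu x+\sigma y$ with a unit vector $y\perp x$. In
the basis $(x,y)$ we have $A_j=\sigma M$, where
\[
M=\begin{pmatrix}\sigma&-\mu\\1-\mu&-\sigma\end{pmatrix},\qquad
M^*M=\begin{pmatrix}1-\mu-\alpha&-\sigma\\-\sigma&\mu-\alpha\end{pmatrix}.
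\]
Let $\pi:=\pi(x,y)$ and $t:=\mu+\langle y|\gamma y\rangle-1$. Then (P) gives $\pi\ge0$ and (Q)
gives $\pi\ge t$. The compression of $\Gamma$ to $\mathrm{span}\{x,y\}^{\otimes2}$ is
$\pi(1-\Ex)$, and $M$ is traceless. Hence $\trr{(M^*\otimes M)\Gamma}=-\pi(1-2\alpha)$. Also
$\tr{\gamma M^*M}=\alpha+t(\mu-\alpha)$. Thus
\[
\|M\|_\G^2\le\alpha-(\pi-t)(\mu-\alpha)-\pi(1-\mu-\alpha)\le\alpha,
\]
because the diagonal entries of $M^*M$ are nonnegative.
\end{proof}

\subsection{Optimality}

The examples are spin-squeezed states. Let $e_1,f_1,\dots,e_N,f_N$ be orthonormal, let
$0<\theta<\pi/2$, and let $X$ project onto the span of the vectors
$\cos\theta\,e_j+\sin\theta\,f_j$. Denote by $|l\rangle$ the normalized sum of all
$\varphi_1\wedge\dots\wedge\varphi_N$ with $\varphi_j\in\{e_j,f_j\}$ and exactly $l$ factors
$f_j$. Fix a finitely supported unit vector $\psi\in\ell^2(\mathbb N_0)$ which vanishes at odd
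$l$, and put $\nu:=\sum_ll|\psi_l|^2$ and $\Psi:=\sum_l\psi_l|l\rangle$.

Each pair $(e_j,f_j)$ holds exactly one particle and $l$ is even, so $\gamma$ is diagonal:
$\gamma e_j=(1-\nu/N)e_j$ and $\gamma f_j=(\nu/N)f_j$. As $N\to\infty$,
\[
a^2\to\nu,\qquad b/N\to\cos^2\theta,\qquad w/N\to\sin^2\theta\cos^2\theta .
\]
The second quantization of $X$ acts on the vectors $|l\rangle$ as
\[
(N-l)\cos^2\theta+l\sin^2\theta+\sin\theta\cos\theta\,(J+J^*),\qquad
J^*|l\rangle=\sqrt{(l+1)(N-l)}\,|l+1\rangle .
\]
Let $d$ be the annihilation operator of the harmonic oscillator on $\ell^2(\mathbb N_0)$. It
follows that $\|X\|_\G^2/w\to\|(d+d^*)\psi\|^2$, and so $T(X)/w\to\|(d+d^*)\psi\|^2-1$.

For $\zeta>0$, the squeezed vacuum $\psi=\exp(\frac\zeta2(d^2-d^{*2}))(1,0,0,\dots)$ vanishes at
odd $l$ and has $\nu=\sinh^2\zeta$ and $\|(d+d^*)\psi\|^2=e^{-2\zeta}$. Both quantities are the
limits of their values on normalized truncations of $\psi$. Along a diagonal sequence, therefore,
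\[
a\to\sinh\zeta,\qquad\frac{T(X)}w\to e^{-2\zeta}-1=-2e^{-\zeta}\sinh\zeta,\qquad
\frac{T(X)}{ab}\to-2e^{-\zeta}\sin^2\theta .
\]
Since $e^{-\zeta}=\sqrt{1+a_0^2}-a_0$ for $a_0=\sinh\zeta$, this completes the proof of Theorem
\ref{B}. Letting $\zeta\to0$ and $\theta\to\pi/2$ completes the proof of Theorem \ref{A}.

\section{Accuracy of the Hartree--Fock Approximation}

In this section we prove Theorem \ref{C}. The energy is written as an integral over balls in
Section 5.1, and the HF operator is studied in Section 5.2. The local correlation inequality is
Theorem \ref{loc} in Section 5.3. It is integrated in Section 5.4.

Throughout, $\fh=L^2(\mathbb R^3;\mathbb C^2)$ and $L:=\log Z$. The letters $C,c$ denote positive
universal constants, $\rho_A$ is the density of an operator $A\ge0$, and a number is called
dyadic if it lies in $2^{\mathbb Z}$.

\subsection{Preparation}

We may assume $\cE(\gamma,\Gamma)\le E_\hf(Z)\le0$. The Lieb--Thirring inequality
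$\tr{-\Delta\gamma}\ge c\int\rho_\gamma^{5/3}$ \cite{LT}, the P-Condition, and the bound
$\|\rho*|x|^{-1}\|_\infty\le C\|\rho\|_1^{1/6}\|\rho\|_{5/3}^{5/6}$ give
\begin{equation}\label{apriori}
\int\rho_\gamma^{5/3}\le CZ^{7/3},\qquad\|\rho_\gamma*|x|^{-1}\|_\infty\le CZ^{4/3},\qquad
\cE(\gamma,\Gamma)\ge-CZ^{7/3}.
\end{equation}
In particular we may assume that $Z$ is large. We use the following known facts.
\begin{itemize}
\item[a)] The HF energy is attained by a projection $P$ of rank $Z$. Let
$\phi:=Z|x|^{-1}-\rho_P*|x|^{-1}$, and let $K$ have the kernel $P(x,y)/|x-y|$. Then $P$ projects
onto eigenvectors for the $Z$ lowest eigenvalues of $-\Delta-\phi-K$, and these are nonpositive.
See \cite{LS1} and \cite[Section 3]{Sol}.
\item[b)] The neutral Thomas--Fermi potential $\phi_\TF=Z|x|^{-1}-\rho_\TF*|x|^{-1}$ lies between
two constant multiples of $\min\{Z|x|^{-1};|x|^{-4}\}$, and $\rho_\TF=c\,\phi_\TF^{3/2}$
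\cite{LS2}.
\item[c)] There is a universal $\varepsilon_0>0$ with
$|\phi(x)-\phi_\TF(x)|\le C(|x|^{-4+\varepsilon_0}+1)$ \cite[Theorem 1.4]{Sol}. The kinetic energy
$-\frac12\Delta$ used there differs from ours by a dilation.
\end{itemize}
The bounds \eqref{apriori} also hold for $\rho_P$, and $0\le K\le\rho_P*|x|^{-1}$. Let $-\mu\le0$
be the highest occupied eigenvalue and set
\[
W:=\phi-\mu,\qquad h:=-\Delta-W-K,\qquad F_E:=\one[|h|\le E].
\]
Then $P$ commutes with $h$, and $hP\le0\le hP^\perp$. Define
\[
\delta:=\gamma-P,\qquad S:=P^\perp\gamma P^\perp+P\bg P=\delta^2+\gamma\bg,\qquad
e:=\tr{h\delta}=\tr{|h|S}\ge0 .
\]
Note that $0\le S\le1$ and that $S$ commutes with $P$.

Fix a nonzero smooth radial function $0\le\chi\le1$ supported in the unit ball. Let $X=X_{r,z}$ be
multiplication by $\chi((x-z)/r)$, and let $B:=B(z,r)$. Scaling and rotation invariance give a
smooth version of the Fefferman--de la Llave identity \cite{FdL,HS},
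\begin{equation}\label{fdl}
\frac1{|x-y|}=c_\chi\int_0^\infty\frac{\dd r}{r^5}\int\dd z\;X_{r,z}(x)X_{r,z}(y).
\end{equation}
We expand the HF functional around $P$ and drop the nonnegative direct energy of
$\rho_\gamma-\rho_P$. Since $\tr\delta=0$, the result is
\begin{equation}\label{energy}
\cE(\gamma,\Gamma)-E_\hf(Z)\ge e-\frac{c_\chi}2\int_0^\infty\frac{\dd r}{r^5}\int\dd z\;\Phi,
\qquad\Phi:=\tr{X\delta X\delta}-T(X).
\end{equation}

There are two simple bounds on $\Phi$. Let $b_P:=\tr{XP}$. From \eqref{triv} and
$\tr{X\delta X\delta}\le\tr{X\gamma X\gamma}+\tr{XPXP}$ we get
\begin{equation}\label{Phi1}
\Phi\le\min\{b;b^2\}+\min\{b_P;b_P^2\}.
\end{equation}
Next, let $\Sigma:=\|P^\perp XP\|_2^2+\tr{XS}$. We have
$w\le2\|P^\perp XP\|_2^2+4\,\tr{X^2\delta^2}$ and $-T(X)\le\|X\|_0^2$. Hence
\begin{equation}\label{Phi2}
\|X\|_0^2\le4\Sigma,\qquad\Phi\le5\Sigma .
\end{equation}

The excitation energy in $B$ is measured by
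\begin{equation}\label{eta}
\eta:=\sum_{E\text{ dyadic}}r^2E\,\nu(E),\qquad\nu(E):=\tr{\one_BF_E^\perp SF_E^\perp}.
\end{equation}
Since $\sum_EE\,F_E^\perp\le2|h|$, it obeys
\begin{equation}\label{etaint}
\int\eta\,\dd z\le Cr^5e .
\end{equation}

\subsection{Estimation of the Spectral Projections}

Define a local length and a local Fermi momentum by
\[
\ell(x):=|x|+Z^{-1},\qquad p(x)^2:=\min\{Z\ell(x)^{-1};\ell(x)^{-4}\}+1 .
\]
Both vary by a bounded factor on $B(x,\frac34\ell(x))$. Moreover $p\ge1$, $p\ell\ge1$, and
$p\ell^2\le C$ for $|x|\le1$. There is a universal $R_0>0$ such that
\begin{equation}\label{phi}
|\phi(x)|\le Cp(x)^2\quad\Big(|x|\ge\frac1{4Z}\Big),\qquad
\phi(x)\ge cp(x)^2\quad(|x|\le R_0).
\end{equation}
For $|x|\le c_1Z^{-1/3}$ with small $c_1$, this follows from $0\le Z|x|^{-1}-\phi\le CZ^{4/3}$.
For larger $|x|$ it follows from b) and c). We write $B_x:=B(x,|x|/2)$.

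If $F$ is a spectral projection of $h$ for a bounded interval, then its range lies in $H^2$, and
$\rho_F(x)\le2\sup|u(x)|^2$, where the supremum runs over unit vectors $u$ in the range.

\begin{lem}\label{dens}
If $\Lambda\ge p(x)$, the density of $\one[h\le\Lambda^2]$ at $x$ is at most $C\Lambda^3$. In
particular $\rho_P\le Cp^3$. Furthermore, $\|\one_{B_x}K\|\le Cp(x)$ for $|x|\ge1/Z$, and
$\mu\le C$.
\end{lem}

\begin{proof}
Let $u$ be a unit vector in the range of $\one[h\le\Lambda^2]$.

a) Let $|x|\le1/Z$, so that $\Lambda\ge cZ$. As $-\Delta-\phi-K\ge-Z^2/4$, we have $\mu\le Z^2/4$
and $\|hu\|\le C\Lambda^2$. Hardy's inequality and \eqref{apriori} give
$\|\Delta u\|\le C\Lambda^2+2Z\|\Delta u\|^{1/2}$. Hence
$\|u\|_\infty^2\le C\|\Delta u\|^{3/2}\le C\Lambda^3$.

b) We claim that, for any $x\ne0$ and $\Lambda>0$,
\begin{equation}\label{star}
\Lambda\ge2/|x|,\quad\sup_{B_x}W\le\Lambda^2,\quad\|\one_{B_x}K\|\le\Lambda^2
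\quad\Longrightarrow\quad|u(x)|^2\le C\Lambda^3 .
\end{equation}
We add a variable, as in \cite{JL}. The function $U(\cdot,t):=\cosh(t\sqrt h)u$ has $L^2$-norm at
most $\cosh1$ for $|t|\le1/\Lambda$, and it solves $(\Delta+\partial_t^2)U=-WU-KU$. Let
$\mathbb B\subset\mathbb R^4$ be the ball of radius $1/\Lambda$ around $(x,0)$. By Kato's
inequality, $(\Delta+\partial_t^2)|U|\ge-g$ on $\mathbb B$, where $g:=\Lambda^2|U|+|KU|$ obeys
$\|g(\cdot,t)\|_{L^2(B_x)}\le C\Lambda^2$. The mean value inequality and the Cauchy--Schwarz
inequality in $y$ give
\[
|u(x)|\le C\Lambda^4\int_{\mathbb B}|U|+C\int_{\mathbb B}\frac{g(y,t)}{|y-x|^2+t^2}
\le C\Lambda^{3/2}+C\Lambda^2\int_{|t|\le1/\Lambda}\frac{\dd t}{|t|^{1/2}}\le C\Lambda^{3/2}.
\]

c) Let $m:=\sup\rho_P/p^3$. This is finite because $P$ has finite rank and range in $H^2$. Let
$|x|\ge1/Z$ and $p=p(x)$. By \eqref{fdl}, $K=c_\chi\int r^{-5}\dd r\int\dd z\,XPX$. We split this
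integral at $s:=(1+m)^{-1/3}/(16p)\le|x|/8$. The part $r\ge s$ lies between $0$ and $C/s$. The
kernel of the part $r<s$ is supported in $|y-y'|\le2s$ and bounded by
$\sqrt{\rho_P(y)\rho_P(y')}/|y-y'|$. Schur's test yields
\[
\|\one_{B_x}K\|\le C/s+Cs^2mp^3\le C(1+m)^{1/3}p .
\]
By \eqref{phi} we can apply \eqref{star} with $\Lambda^2=C(1+m)^{1/3}p^2$. Together with a), this
gives $m\le C(1+m)^{1/2}$, that is, $m\le C$. The bound on $K$ follows. The first assertion for
$|x|\ge1/Z$ now follows from \eqref{star} with $C\Lambda$ in place of $\Lambda$.

d) Let $Z^{-1/3}\le R\le1$. By Newton's theorem, $R$ times the average of $\phi$ over the sphere
$|x|=R$ equals $f(R):=Z-\int\rho_P(y)\min\{1;R/|y|\}\,\dd y$. Thus
\[
f(R)-2f(2R)+f(3R)=\int\rho_P(y)\,q(|y|/R)\,\dd y,\qquad q(t):=\min\{1-1/t;\ 3/t-1\}_+ .
\]
The same identity holds in Thomas--Fermi theory, where the right side is at least $cR^{-3}$.
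By fact c) of Section 5.1,
\[
\int_{R\le|y|\le3R}\rho_P\ge cR^{-3}-C(R^{-3+\varepsilon_0}+R).
\]
If $W\le0$ on $\{|y|\ge R/2\}$, then \eqref{star} with $\Lambda=C/R$ bounds the left side by a
universal constant; here we use $\|\one_{B_x}K\|\le Cp(x)\le CR^{-2}$ for $|x|\ge R$. For a
sufficiently small universal $R$ this is a contradiction. Hence
$\mu\le\sup_{|y|\ge R/2}\phi\le C$.
\end{proof}

The next lemma resolves the spectrum near the Fermi level down to the scale $p/\ell$. Its proof
is a Morawetz multiplier argument; compare \cite{PV}.

\begin{lem}\label{clus}
With $p$ and $\ell$ evaluated at $x$, the following holds.
\begin{itemize}
\item[i)] If $|x|\le1$ and $E>0$, then $\rho_{F_E}(x)\le C(pE+E^{3/2}+p^2/\ell)$.
\item[ii)] If $|x|\le1/L$, $r\le\ell/8$ and $E\le2p/\ell$, then
$\|\one_{B(x,r)}F_E\|^2\le Cr/\ell$.
\end{itemize}
\end{lem}

\begin{proof}
By monotonicity we may assume $E\ge p/\ell$. If $|x|\le1/Z$, then $p\ell\le C$, and i) follows
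from Lemma \ref{dens}. So does ii), since the squared norm is at most
$\tr{\one_{B(x,r)}F_E}\le Cr^3Z^3$. Lemma \ref{dens} also gives i) for $E\ge2p^2$.

It remains to treat $1/Z\le|x|\le1$ and $p/\ell\le E\le2p^2$. As $\Delta\phi=4\pi\rho_P$ away from
the origin, the interior gradient estimate for Poisson's equation gives
\[
\sup_{B_x}|\nabla W|\le C(p^2/\ell+\ell p^3)\le Cp^2/\ell\le CpE .
\]
Let $u=F_Eu$ be a unit vector. Then $(-\Delta-W)u=hu+Ku$ has norm at most $E+Cp\le CE$ in
$L^2(B_x)$. Testing this equation with $u$ times the square of a cutoff function shows
$\|\nabla u\|_{L^2(B(x,|x|/3))}\le Cp$. Let $v$ be $u$ times a smooth cutoff function at scale
$|x|$, supported in $B(x,|x|/3)$ and equal to $1$ on $B(x,|x|/4)$. With $g:=(-\Delta-W)v$ we have
$\|\nabla v\|\le Cp$ and $\|g\|\le C(E+p/\ell)\le CE$. Hence
\[
\Theta:=2\|g\|\|\nabla v\|+\|v\|^2\sup_{B_x}|\nabla W|\le CpE .
\]
We claim that, for all $r>0$,
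\begin{equation}\label{mor}
4\pi|v(x)|^2\le\Theta,\qquad\int_{B(x,r)}W|v|^2\le\tfrac32r\Theta .
\end{equation}
By density in $H^2$ it suffices to check this for $v\in C_c^\infty(B_x)$. In polar coordinates
$(s,\omega)$ around $x$, put $\psi:=sv$ and
\[
I(s):=\int_{S^2}\big(|\partial_s\psi|^2+W|\psi|^2-s^{-2}|\nabla_\omega\psi|^2\big)\dd\omega .
\]
From $\partial_s^2\psi=-W\psi-sg-s^{-2}\Delta_\omega\psi$ we get
\[
I'(s)=\int_{S^2}\big((\partial_sW)|\psi|^2-2\re(s\bar g\cdot\partial_s\psi)
+2s^{-3}|\nabla_\omega\psi|^2\big)\dd\omega .
\]
Since $\iint|\partial_s\psi|^2\,\dd\omega\,\dd s=\|\partial_sv\|^2$, integration from $s$ to
infinity yields
\[
I(s)+2\int_s^\infty\!\!\int_{S^2}t^{-3}|\nabla_\omega\psi|^2\,\dd\omega\,\dd t\le\Theta .
\]
As $I(0)=4\pi|v(x)|^2$, this gives the first part of \eqref{mor}, as well as
$\iint s^{-3}|\nabla_\omega\psi|^2\le\Theta/2$. Integrating $I(s)\le\Theta$ over $(0,r)$ gives the
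second part.

The first part proves i). In the situation of ii), we have $r\le|x|/4$, and $W\ge cp^2$ on
$B(x,r)$ by \eqref{phi} and $\mu\le C$. Hence $\int_{B(x,r)}|u|^2\le CrE/p\le Cr/\ell$.
\end{proof}

Such bounds control commutators with $P$; see \cite{FM,CL} for related estimates. We use the
Thomas--Reiche--Kuhn sum rule for this purpose.

\begin{lem}\label{Sig}
For $r\le1$, all $z$, and all dyadic $E$,
\[
\Sigma\le3\,\tr{\one_BF_E}+\frac C{1+r^2E}\int_B\rho_P+\frac{2\eta}{r^2E}.
\]
\end{lem}

\begin{proof}
From $S\le2F_E+2F_E^\perp SF_E^\perp$ we get $\tr{XS}\le2\,\tr{\one_BF_E}+2\eta/(r^2E)$. Let
$(u_i)$ be an orthonormal basis of the range of $P$ with $hu_i=\epsilon_iu_i$. The sum
$\sum_{i,j}(\epsilon_j-\epsilon_i)|\langle u_j|Xu_i\rangle|^2$ vanishes, and $hP^\perp\ge0$.
Therefore
\begin{align*}
\sum_i|\epsilon_i|\,\|P^\perp Xu_i\|^2&\le\sum_i\langle Xu_i|(h-\epsilon_i)Xu_i\rangle\\
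&=\int|\nabla X|^2\rho_P+\frac12\iint|P(x,y)|^2\frac{(X(x)-X(y))^2}{|x-y|}
\le\frac C{r^2}\int_B\rho_P .
\end{align*}
In the last step the fraction was bounded by $Cr^{-1}(\one_B(x)+\one_B(y))$. Treating the indices
with $|\epsilon_i|\le E$ separately, we obtain
$\|P^\perp XP\|_2^2\le\tr{\one_BF_E}+C(r^2E)^{-1}\int_B\rho_P$. Also
$\|P^\perp XP\|_2^2\le\int_B\rho_P$, which covers the case $r^2E\le1$.
\end{proof}

\subsection{Estimation of the Local Correlation}

Let $r_0:=Z^{-4/3}$ and $r_1:=1/L$. The main estimate is the following.

\begin{thm}\label{loc}
Let $|z|\le r_1$ and $r_0\le r\le\ell/8$, where $p$ and $\ell$ are evaluated at $z$. With $k:=rp$,
\[
\Phi\le C\sqrt L\,\big(k^{3/2}\eta^{1/2}+\eta+\eta/k\big)+Cr^4p^2/\ell^2 .
\]
\end{thm}

We first isolate the algebraic step.

\begin{lem}\label{dec}
Let $X=D+A+A^*$ with $D=D^*$, $\|A\|_\G\le s$ and $\|A\|_0\le s$. Then
\[
T(X)\ge-4s\|X\|_0-(\|D\|_0+4s)^2 .
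\]
\end{lem}

\begin{proof}
By the symmetry of $T$,
\[
T(X)=T(D+2A^*,D+2A)-2T(A^*,A)+2\re T(A,A).
\]
By \eqref{TG}, the first term is at least $-(\|D\|_0+2s)^2$, and $T(A^*,A)\le s^2$. Moreover,
$\|A^*\|_\G^2=T(A^*,A)+\|A^*\|_0^2\le(s+\|A^*\|_0)^2$ and $\|A^*\|_0\le\|X\|_0+\|D\|_0+s$. Thus
\[
|T(A,A)|\le s\|A^*\|_\G+s\|A^*\|_0\le s\,(2\|X\|_0+2\|D\|_0+3s).
\]
Adding these bounds proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{loc}]
a) \emph{The decomposition.} Let $E_0$ be the smallest dyadic number $\ge p/\ell$, let
$E_j:=2^jE_0$, and let $J$ be minimal with $E_J\ge4(p^2+r^{-2})$. Then $1\le J\le CL$. Put
$G_j:=F_{E_j}$ for $0\le j<J$ and $G_J:=\one[h\le E_J]$. Define
\begin{gather*}
\Pi_j:=G_j-G_{j-1},\qquad M_j:=\tfrac12(G_j+G_{j-1})\qquad(1\le j\le J),\\
\Pi_{J+1}:=1-G_J,\qquad M_{J+1}:=G_J .
\end{gather*}
All these operators commute with $P$. Telescoping shows that, for every bounded $Y$,
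\begin{equation}\label{tel}
Y=G_0YG_0+\Pi_{J+1}Y\Pi_{J+1}+\sum_{j=1}^{J+1}\big(M_jY\Pi_j+\Pi_jYM_j\big).
\end{equation}
Set $n_j:=\tr{XM_j^2}$ and $\nu_j:=\tr{X\Pi_jS\Pi_j}$. Lemmata \ref{dens} and \ref{clus} i) give
\[
n_j\le Cr^3E_j\big(p+\sqrt{E_j}\big)\le C(1+k)r^2E_j .
\]
We have $\Pi_j=F_{E_{j-1}}^\perp-F_{E_j}^\perp$ for $j<J$, as well as
$\Pi_J=F_{E_{J-1}}^\perp-P^\perp F_{E_J}^\perp$ and $\Pi_{J+1}=P^\perp F_{E_J}^\perp$. As $S$
commutes with $P$, it follows that $\nu_j\le2\nu(E_{j-1})+2\nu(E_j)$ for all $j$, and that
$\nu_{J+1}\le\nu(E_J)\le\eta$. By \eqref{eta} and the Cauchy--Schwarz inequality,
\begin{equation}\label{s}
s:=2\sum_{j=1}^{J+1}\sqrt{n_j\nu_j}\le C\sqrt{(1+k)L\eta}.
\end{equation}
For the states nearest to the Fermi level, both parts of Lemma \ref{clus} give
\begin{equation}\label{om}
\xi^2:=\|X^{1/2}G_0\|^2\,\|X^{1/2}G_0\|_2^2\le C\,\frac r\ell\cdot\frac{r^3p^2}\ell .
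\end{equation}

b) \emph{The truncated term.} By \eqref{tel}, $X=D+A+A^*$ with
\[
D:=G_0XG_0+\Pi_{J+1}X\Pi_{J+1},\qquad
A:=\sum_{j=1}^{J+1}\big(M_jX\Pi_jP^\perp+P\Pi_jXM_j\big).
\]
We apply Lemma \ref{fac} i) to $(M_jX^{1/2})(X^{1/2}\Pi_jP^\perp)$ and Lemma \ref{fac} ii) to
$(P\Pi_jX^{1/2})(X^{1/2}M_j)$; this is where (Q) is used. Since $P^\perp\gamma P^\perp\le S$ and
$P\bg P\le S$, each product is at most $\sqrt{n_j\nu_j}$ in both seminorms. Hence
$\|A\|_\G\le s$ and $\|A\|_0\le s$. Also
\[
\|D\|_0\le\|G_0XG_0\|_2+\|X^{1/2}\Pi_{J+1}\gamma^{1/2}\|_2\le\xi+\sqrt\eta .
\]
Lemma \ref{dec} and \eqref{Phi2} yield $-T(X)\le C(s\sqrt\Sigma+s^2+\xi^2+\eta)$.

c) \emph{The exchange term.} We use \eqref{tel} with $Y=\delta$. Since $\|\delta\|\le1$ and
$\|\delta\Pi_jX^{1/2}\|_2^2\le\nu_j$,
\[
\tr{X\delta X\delta}^{1/2}=\|X^{1/2}\delta X^{1/2}\|_2\le\xi+\sqrt\eta+s .
\]
Thus $\Phi\le C(s\sqrt\Sigma+s^2+\xi^2+\eta)$. If $s^2\le\Sigma$, then $s^2\le s\sqrt\Sigma$. If
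not, then $\Phi\le5\Sigma\le5s\sqrt\Sigma$. In both cases
\begin{equation}\label{Phi3}
\Phi\le C\big(s\sqrt\Sigma+\xi^2+\eta\big).
\end{equation}

d) \emph{Conclusion.} In Lemma \ref{Sig} choose $r^2E$ within a factor $2$ of $\min\{k;k^2\}$. We
have $\int_B\rho_P\le Ck^3$, and $\tr{\one_BF_E}\le C\min\{k^2;k^3\}$ by Lemma \ref{clus} i).
Therefore
\[
(1+k)\Sigma\le C\big(k^3+\eta+\eta/k^2\big).
\]
Inserting this, \eqref{s} and \eqref{om} into \eqref{Phi3} proves the theorem.
\end{proof}

\subsection{Integration over the Balls}

We estimate the integral of $r^{-5}\Phi$ in \eqref{energy} over four regions. In b)--d) it is
understood that $r_0\le r\le r_1$.

a) \emph{Very small and very large radii.} We have $\int b\,\dd z\le Cr^3Z$ and, by Young's
inequality and \eqref{apriori}, $\int b^{5/3}\dd z\le Cr^5Z^{7/3}$. The same holds for $b_P$.
Since $\min\{b;b^2\}\le b^{5/3}$, \eqref{Phi1} shows that the radii $r\le r_0$ and $r\ge r_1$
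contribute at most $C(r_0Z^{7/3}+Z/r_1)\le CZL$.

b) \emph{Balls near the nucleus: $r>\ell(z)/8$.} Here $Zr\ge1/8$ and $B\subset B(0,9r)$, where
$p(y)^2\le CZ/|y|$. Choose $r^2E$ within a factor $2$ of $(Zr)^{1/2}$. Lemmata \ref{dens} and
\ref{clus} i) give $\int_B\rho_P\le C(Zr)^{3/2}$ and $\tr{\one_BF_E}\le CZr$. By \eqref{Phi2} and
Lemma \ref{Sig}, $\Phi\le C(Zr+\eta)$. Since $|z|\le8r$, \eqref{etaint} shows that the
contribution is at most $C(ZL+e/L)$.

c) \emph{Outer balls: $r\le\ell(z)/8$ and $|z|\ge r_1$.} On $B$ we have $p\le p_1:=CL^2$. For
dyadic $E\ge p_1^2$ and $F:=\one[h\le E]$, the inequality $\gamma\le2F+2F^\perp\gamma F^\perp$ and
Lemma \ref{dens} give
\[
b\le Cr^3E^{3/2}+\frac{2\eta}{r^2E}.
\]
Taking $r^2E$ comparable to $(rp_1)^2+\eta^{2/5}$, we find $b\le C\max\{(rp_1)^3;\eta^{3/5}\}$.
Hence either $b^{4/3}\le Crp_1b$ or $b^{5/3}\le C\eta$. Also $b_P^{4/3}\le Crp_1b_P$. By
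\eqref{Phi1},
\[
\Phi\le Crp_1(b+b_P)+C\eta,
\]
and the contribution is at most $C(ZL^3+e/L)$.

d) \emph{Inner balls: $r\le\ell(z)/8$ and $|z|\le r_1$.} Here $p(z)\ge cL^2$. The definition of
$p$ gives $\int_{|z|\le1}p^3\le CZ$ and $\int_{|z|\le1}p^2/\ell^2\le CZL$. By Theorem \ref{loc},
\eqref{etaint} and the Cauchy--Schwarz inequality, for each $r$,
\[
\int\Phi\,\dd z\le C\sqrt L\,\Big(r^4\sqrt{Ze}+r^5e+\frac{r^4e}{L^2}\Big)+Cr^4ZL .
\]
Since $\int_{r_0}^{r_1}\dd r/r\le CL$, the contribution is at most
$C(L^{3/2}\sqrt{Ze}+e/\sqrt L+ZL^2)$.

Collecting a)--d) in \eqref{energy}, we arrive at
\[
\cE(\gamma,\Gamma)-E_\hf(Z)\ge\big(1-CL^{-1/2}\big)e-CL^{3/2}\sqrt{Ze}-CZL^3 .
\]
For large $Z$ the first coefficient is at least $\frac12$. Minimizing over $e\ge0$ gives the lower
bound $-CZL^3$. The density matrices of any normalized wave function in the form domain of $H(Z)$
satisfy the hypotheses of Theorem \ref{C}, so the bound on $E_\gs(Z)$ follows. \qed

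\section{Summary}

The G- and P-Conditions imply the fermion correlation estimate in the optimal form
\[
\trr{(X\otimes X)\Gamma^{(\mathrm T)}}\ge-\tr{X\gamma}\,
\min\Big\{1;\ 2\sqrt{\tr{X(\gamma-\gamma^2)}}\Big\},\qquad0\le X\le1 .
\]
With the Q-Condition one has in addition the sharp variance bound
$\|X\|_\G^2\ge(\sqrt{1+a^2}-a)^2w$ for projections. For neutral atoms, the infimum
$E_{\mathrm{GPQ}}(Z)$ of $\cE$ over all pairs allowed in Theorem \ref{C} obeys
\[
E_\hf(Z)-CZ(\log Z)^3\le E_{\mathrm{GPQ}}(Z)\le E_\gs(Z)\le E_\hf(Z).
\]
The third power of the logarithm is not expected to be optimal, and we have not proved a matching
lower bound on $E_\hf(Z)-E_\gs(Z)$. Our proof of Theorem \ref{C} does not cover molecules,
because it relies on the atomic potential estimate of \cite{Sol}.

\begin{thebibliography}{99}
\bibitem{Bach} V.~Bach, Error bound for the Hartree--Fock energy of atoms and molecules,
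\emph{Commun. Math. Phys.} 147 (1992), 527--548.
\bibitem{BKM} V.~Bach, H.~K.~Kn\"orr, E.~Menge, Fermion correlation inequalities derived from G-
and P-conditions, \emph{Doc. Math.} 17 (2012), 451--481; arXiv:1203.3086.
\bibitem{BLPS} N.~Benedikter, S.~Lill, M.~Porta, B.~Schlein, Upper bound on the correlation energy
of a dense Fermi gas in the thermodynamic limit, arXiv:2610.25262.
\bibitem{BNPSS} N.~Benedikter, P.~T.~Nam, M.~Porta, B.~Schlein, R.~Seiringer, Correlation energy
of a weakly interacting Fermi gas, \emph{Invent. Math.} 225 (2021), 885--979.
\bibitem{BCGP} K.~Burke, A.~Cancio, T.~Gould, S.~Pittalis, Locality of correlation in density
functional theory, arXiv:1602.08546.
\bibitem{CL} E.~C\'ardenas, L.~Lafleche, Commutator estimates and quantitative local Weyl's law
for Schr\"odinger operators with non-smooth potentials, arXiv:2501.01381.
\bibitem{Chr} M.~R.~Christiansen, Hilbert--Schmidt estimates for fermionic 2-body operators,
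arXiv:2305.00834.
\bibitem{CHN} M.~R.~Christiansen, C.~Hainzl, P.~T.~Nam, The correlation energy of the electron gas
in the mean-field regime, preprint (2024).
\bibitem{FdL} C.~Fefferman, R.~de la Llave, Relativistic stability of matter I, \emph{Rev. Mat.
Iberoamericana} 2 (1986).
\bibitem{FM} S.~Fournais, S.~Mikkelsen, An optimal semiclassical bound on commutators of spectral
projections with position and momentum operators, \emph{Lett. Math. Phys.} 110 (2020).
\bibitem{GS} G.~M.~Graf, J.~P.~Solovej, A correlation estimate with applications to quantum
systems with Coulomb interactions, \emph{Rev. Math. Phys.} 6 (1994), 977--997.
\bibitem{HPR} C.~Hainzl, M.~Porta, F.~Rexze, On the correlation energy of interacting fermionic
systems in the mean-field regime, \emph{Commun. Math. Phys.} 374 (2020); arXiv:1806.11411.
\bibitem{HS} C.~Hainzl, R.~Seiringer, General decomposition of radial functions on $\mathbb R^n$
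and applications to $N$-body quantum systems, \emph{Lett. Math. Phys.} 61 (2002), 75--84.
\bibitem{JL} D.~Jerison, G.~Lebeau, Nodal sets of sums of eigenfunctions, in \emph{Harmonic
Analysis and Partial Differential Equations}, Univ. Chicago Press, 1999.
\bibitem{KR} H.~Kunz, R.~Rueedi, Atoms and quantum dots with a large number of electrons: the
ground state energy, arXiv:0912.4463.
\bibitem{LS1} E.~H.~Lieb, B.~Simon, The Hartree--Fock theory for Coulomb systems, \emph{Commun.
Math. Phys.} 53 (1977), 185--194.
\bibitem{LS2} E.~H.~Lieb, B.~Simon, The Thomas--Fermi theory of atoms, molecules and solids,
\emph{Adv. Math.} 23 (1977), 22--116.
\bibitem{LT} E.~H.~Lieb, W.~Thirring, Bound for the kinetic energy of fermions which proves the
stability of matter, \emph{Phys. Rev. Lett.} 35 (1975), 687--689.
\bibitem{PV} B.~Perthame, L.~Vega, Morrey--Campanato estimates for Helmholtz equations,
\emph{J. Funct. Anal.} 164 (1999), 340--355.
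\bibitem{Sol} J.~P.~Solovej, The ionization conjecture in Hartree--Fock theory, \emph{Ann. of
Math.} 158 (2003), 509--576.
\end{thebibliography}

\end{document}
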